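\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{fullpage}
\usepackage[boxruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\ground}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ALG}{\mathrm{ALG}}
\DeclareMathOperator{\score}{score}
\SetKw{Break}{break}

\title{Asymptotically optimal approximations for submodular $k$-set packing and general $k$-exchange systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study monotone submodular maximization over $k$-set packings and over the independent sets of a $k$-exchange system. Ward \cite{Ward} gave a $(k+3)/2+\epsilon$ approximation for both problems. We show that their approximation thresholds differ, and we determine both asymptotically. For $k$-set packing we give a deterministic $k/4+o(k)$ approximation. This is optimal unless $\mathsf{NP}\subseteq\mathsf{BPP}$, and was previously known only for linear objectives. For $k$-exchange systems we give a deterministic $(k+2)/2+\epsilon$ approximation for every $k\ge4$ and a $2.532$ approximation for $k=3$, and we prove that polynomially many oracle queries do not suffice to attain $(k+1)/2$. For linear objectives and $k\ge4$, the threshold in $k$-exchange systems is exactly $k/2$. The leading constants $1/4$ and $1/2$ remain the same for non-monotone objectives.
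\end{abstract}

\section{Introduction}

An instance of \emph{submodular $k$-set packing} consists of a family $\ground$ of $n$ sets, each of size at most $k$, and a value oracle for a submodular function $f:2^\ground\to\reals_+$. The goal is to find a subfamily of pairwise disjoint sets of maximum value. We take $f$ to be monotone except in Section \ref{sec:nonmon}. The \emph{weighted} problem is the case of a linear $f$, and the \emph{unweighted} problem is the case $f(S)=|S|$.

For the unweighted problem, local search attains the ratio $k/2+\epsilon$ with exchanges of constant size \cite{HS}, and $(k+1)/3+\epsilon$ with exchanges of logarithmic size \cite{Cygan}. For the weighted problem, Berman \cite{Berman} obtained $(k+1)/2+\epsilon$ by a non-oblivious local search on the squares of the weights. After a series of improvements \cite{Neu24,TW,Neu23,ST,TZ}, Hajiaghayi and Mittal \cite{HM} and Hu, Ma, Wu, Zhang, and Chen \cite{Hu} recently reached $k/4+o(k)$. Both papers also show that the constant $1/4$ is optimal. Specifically, for every $\epsilon>0$ and all large $k$, unweighted $k$-set packing is NP-hard under randomized reductions to approximate within $k/(4+\epsilon)$ \cite[Theorem 1.3]{HM}. Their algorithms apply to linear objectives.

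Packings are the independent sets of the graph in which intersecting sets are adjacent. This graph is \emph{$(k+1)$-claw free}: it has no induced $K_{1,k+1}$. Feldman, Naor, Schwartz, and Ward \cite{FNSW} isolated the property of such graphs on which local search relies. We state it in the language of bipartite graphs, writing $N(C)$ for the set of neighbors of $C$.

\begin{definition}[$k$-exchange system \cite{FNSW}]
\label{def:exchange}
A nonempty, downward-closed family $\I\subseteq2^\ground$ is a \emph{$k$-exchange system} if for all $A,B\in\I$ there is a bipartite graph between $A\setminus B$ and $B\setminus A$, of maximum degree at most $k$, such that $(B\setminus N(C))\cup C\in\I$ for every $C\subseteq A\setminus B$. We call it an \emph{exchange graph} for $A$ and $B$.
\end{definition}

The members of $\I$ are called \emph{independent}, and an algorithm accesses them through a membership oracle. Examples include independent sets in $(k+1)$-claw free graphs, $b$-matchings (with $k=2$), and matroid $k$-parity in strongly base orderable matroids \cite{FNSW}.

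\subsection{Related Work}

For monotone submodular objectives in a $k$-exchange system, the greedy algorithm has ratio $k+1$ \cite{FNW}. Feldman et al.\ \cite{FNSW} obtained $k+\epsilon$ for $k\ge2$. They also obtained $(k+1)/2+\epsilon$ for linear objectives and $k+1+1/(k-1)+\epsilon$ for non-monotone ones. Ward \cite{Ward} extended Berman's method to monotone submodular objectives and proved the ratio $(k+3)/2+\epsilon$. For matroid $k$-parity in arbitrary matroids, Feldman and Ward \cite{FW} obtained $0.819k+O(\sqrt k)$, and Singer and Thiery \cite{ST} obtained $k/2+o(k)$. To our knowledge, $\min\{k,(k+3)/2\}+\epsilon$ has remained the best ratio for monotone submodular objectives in $k$-exchange systems, and no leading constant below $1/2$ was known for submodular $k$-set packing.

Larger exchanges improve Berman's algorithm in the linear case. Thiery and Ward \cite{TW} obtained $k/2+1/6+o(1)$ for weighted $k$-set packing with exchanges of constant size, and Neuwohner \cite{Neu24} obtained $k/2+o(1)$ with exchanges of logarithmic size. Wang, Yu, and Yu \cite{WYY} obtained $3/2+\epsilon$ for weighted $3$-set packing, by analyzing local optima with computation trees and adding a second, greedy phase.

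In the oracle model, Feldman, Harshaw, and Karbasi \cite{FHK} proved lower bounds of $k$ for linear objectives and $(1-e^{-1/k})^{-1}$ for monotone submodular objectives in the larger class of $k$-extendible systems. Hajiaghayi and Mittal \cite{HM} showed that the oracle threshold for weighted $k$-matroid intersection is $k/4+o(k)$.

\subsection{Our Contribution}

We prove three main results. Both algorithms are deterministic, and run in polynomial time for fixed $k$ and $\epsilon$.

First, we improve the ratio for $k$-exchange systems for every $k\ge3$. Let
\[
\rho_k=k/2\quad\text{for }k\ne3,\qquad\qquad \rho_3=2^{8/13}<1.532 .
\]
We give a $\rho_k+1+\epsilon$ approximation for monotone submodular objectives, which is a $\rho_k+\epsilon$ approximation for linear ones (Theorem \ref{thm:exchange}). The algorithm is a version of Ward's with larger exchanges. Its analysis combines the computation trees of Wang, Yu, and Yu \cite{WYY} with a new charging inequality that holds for all $k$.

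Second, we show that there is little room for further improvement. For every $k\ge3$, no algorithm making polynomially many oracle queries attains $k/2-\epsilon$ for the cardinality objective, or $(1-e^{-2/k})^{-1}-\epsilon$ for monotone submodular objectives (Theorem \ref{thm:lower}). The latter threshold exceeds $(k+1)/2$. Thus, for every $k\ge4$, we determine the optimal ratio exactly in the linear case, and to within an additive term smaller than $1/2$ in the submodular case. We do not close this last gap.

Third, we give a $k/4+o(k)$ approximation for monotone submodular $k$-set packing, and more generally for independent sets in $(k+1)$-claw free graphs (Theorem \ref{thm:packing} and Corollary \ref{cor:packing}). This halves the best known ratio, and it is asymptotically optimal by the hardness result quoted above. The algorithm builds on the quadratic potential, the descent, and the round-or-cut scheme that Hajiaghayi and Mittal \cite{HM} use for linear objectives. The new ingredients are a relaxation that also chooses the marginal value of each element, and a rounding procedure that turns its failures to collect those values into a separating hyperplane.

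Finally, we extend both algorithms to non-monotone objectives with the same leading constants (Theorem \ref{thm:nonmon}). Ward \cite{Ward} asked whether his technique admits such an extension.

\section{Two Obstacles in the Existing Algorithms}
\label{sec:prelim}

We begin by explaining informally what must change in the known approaches.

Ward's ratio is $1+(k+1)/2$, where the second term comes from Berman's analysis. That analysis is tight when all weights are equal and each element of the current solution has, in the exchange graph, one private neighbor and $k-1$ neighbors that it shares with one other element. Such a solution can be improved by a larger exchange: remove two elements with a common neighbor, and insert that neighbor and their two private neighbors. With unequal weights, gains of this kind may accumulate over a long distance. We will measure them by a recursion on the exchange graph.

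The $k/4$ algorithms for linear objectives face a different difficulty. They round a fractional solution by repeatedly selecting a large group of disjoint sets whose neighborhoods overlap. The cost of deleting the common part of the neighborhoods is then shared by the whole group. A submodular function, however, may give such a group the value of just one of its members, or no value at all once earlier groups have been selected. We will let the rounding refuse these groups. If it must refuse often, then it has found a region that carries much of the fractional solution but little of the optimum.

We now fix notation. We write $f(A\mid B)=f(A\cup B)-f(B)$, and for a vector $y$ we write $y(A)=\sum_{a\in A}y_a$. We assume that every singleton is independent. For monotone $f$ we also assume $f(\emptyset)=0$, since subtracting $f(\emptyset)$ only makes approximation harder. Let $O$ be an optimal solution and let $M=\max_{e}f(e\mid\emptyset)$. If $M\le0$ then $\emptyset$ is optimal, so we assume $0<M\le f(O)$. Fix a linear order $\prec$ on $\ground$ and let $A_{\prec a}=\{b\in A:b\prec a\}$. For $S\subseteq\ground$ and $o\in O$, define
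\[
v_S(o)=f(o\mid S\cup O_{\prec o}).
\]
Note that $v_S(o)=0$ if $o\in S$. The next lemma does not require monotonicity.

\begin{lemma}
\label{lem:marginals}
We have $\sum_{o\in O}v_S(o)=f(O\mid S)$. If $S'\subseteq S$ and $C\subseteq O\setminus S$, then $f(o\mid S'\cup C_{\prec o})\ge v_S(o)$ for each $o\in C$, and hence $f(C\mid S')\ge\sum_{o\in C}v_S(o)$.
\end{lemma}
\begin{proof}
The first sum telescopes. The second claim is submodularity, since $S'\cup C_{\prec o}\subseteq S\cup O_{\prec o}$. Summing it over $o\in C$ gives the third.
\end{proof}

\section{The Algorithm for $k$-Exchange Systems}

Fix $k\ge2$ and $\epsilon\in(0,1]$, and write $\rho=\rho_k$. The potential uses the exponent $p=1$ if $k=2$, $p=13/8$ if $k=3$, and $p=2$ if $k\ge4$. (Exponents other than $2$ were used earlier in \cite{BK,WYY}.) Let
\[
\delta=\frac{\epsilon}{4k},\qquad H=\lceil1/\delta\rceil,\qquad t=k^{2H},\qquad \alpha=\frac{\delta M}{n},\qquad \score(y)=\lfloor(y/\alpha)^p\rfloor\quad(y\ge0).
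\]
Since $p\ge1$, we have
\begin{equation}
\label{eq:score}
y-\alpha\le\alpha\score(y)^{1/p}\le y .
\end{equation}

A \emph{replacement} for the current solution $S$ is a pair $(A,B)$ with $A\subseteq\ground\setminus S$, $B\subseteq S$, $|A|\le t$, $|B|\le kt$, and $(S\setminus B)\cup A\in\I$. As in \cite{Ward}, we evaluate the elements of $A$ by adding them to $S\setminus B$ one at a time:
\[
q^{A,B}_a=\score\bigl(f(a\mid(S\setminus B)\cup A_{\prec a})\bigr)\qquad(a\in A).
\]
As in the streaming algorithm of Chakrabarti and Kale \cite{CK}, an element keeps the value it received on insertion for as long as it stays in the solution. The full procedure is Algorithm \ref{alg:ls}.

\begin{algorithm}[ht]
\caption{Local Search with Large Replacements}
\label{alg:ls}
\DontPrintSemicolon
\KwIn{Oracles for $\I$ and $f$, and the parameters $k$ and $\epsilon$}
$S\gets\emptyset$\;
\While{some replacement $(A,B)$ has $q^{A,B}(A)>q(B)$}{
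  $q_a\gets q^{A,B}_a$ for all $a\in A$\;
  $S\gets(S\setminus B)\cup A$\;
}
\Return $S$\;
\end{algorithm}

\section{Analysis of Algorithm \ref{alg:ls}}

We first check that the stored scores never overstate the value of the solution.

\begin{lemma}
\label{lem:scores}
At all times, every $T\subseteq S$ satisfies $\alpha\sum_{s\in T}q_s^{1/p}\le f(T)$.
\end{lemma}
\begin{proof}
Order $T$ by time of most recent insertion, breaking ties by $\prec$. The score of $s$ was computed from its marginal value with respect to a set containing all its predecessors in $T$. By \eqref{eq:score} and submodularity, $\alpha q_s^{1/p}$ is at most the marginal value of $s$ with respect to those predecessors. These marginal values sum to $f(T)-f(\emptyset)$.
\end{proof}

The next lemma is the only place where the choice of $p$ matters. Put $\theta=(\rho/k)^p$.

\begin{lemma}
\label{lem:numeric}
We have $k\theta\ge1$. Moreover, if $y_1\ge\dots\ge y_d\ge0$ and $d\le k$, then
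\[
y_2^p+\dots+y_d^p\le\theta\,(y_1+\dots+y_d)^p .
\]
\end{lemma}
\begin{proof}
We claim that $k\theta\ge1$ and that $j-1\le\theta j^p$ for $1\le j\le k$. For $k=2$ we have $\theta=1/2$, and for $k\ge4$ we have $\theta=1/4$; the claim is clear in both cases. For $k=3$ we have $\theta=2\cdot3^{-13/8}$. Then $3\theta\ge1$ is equivalent to $3^5\le2^8$, the case $j=2$ is equivalent to $3^{13}\le2^{21}$, and the case $j=3$ is an equality.

Now write $y$ as a combination, with coefficients $c_j\ge0$, of the vectors $(1,\dots,1,0,\dots,0)$ with $j$ ones. The triangle inequality for the $p$-norm gives
\[
(y_2^p+\dots+y_d^p)^{1/p}\le\sum_jc_j(j-1)^{1/p}\le\theta^{1/p}\sum_jjc_j=\theta^{1/p}(y_1+\dots+y_d).\qedhere
\]
\end{proof}

We can now bound the quality of a local optimum in any bipartite graph. The recursion in the following proof, its unfolding into a tree, and the averaging over depths are those used in \cite{WYY} for graphs of degree three.

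\begin{lemma}
\label{lem:local}
Consider a bipartite graph with sides $X$ and $Y$, maximum degree at most $k$, and nonnegative vertex weights $q$. Suppose that $q(C)\le q(N(C))$ for every $C\subseteq X$ with $|C|\le k^{2H}$. Then
\[
\sum_{o\in X}q_o^{1/p}\le\rho\Bigl(1+\frac1H\Bigr)\sum_{s\in Y}q_s^{1/p}.
\]
\end{lemma}
\begin{proof}
Isolated vertices of $X$ have weight $0$, so we may discard them. For each edge $os$ with $o\in X$, set $m^0_{os}=0$ and
\begin{equation}
\label{eq:recursion}
m^{h+1}_{os}=\max\Bigl\{0,\ q_o-\sum_{s'\in N(o)-s}\Bigl(q_{s'}-\sum_{o'\in N(s')-o}m^h_{o's'}\Bigr)\Bigr\},
\qquad r^h_s=q_s-\sum_{o\in N(s)}m^h_{os}.
\end{equation}
By induction, $m^h_{os}$ is nondecreasing in $h$.

We first show that $r^h_s\ge0$ for $h\le H$. We build a rooted tree whose nodes are copies of vertices. The root is a copy of $s$ at level $h$. A copy of $s'\in Y$ at level $j$ has as children one copy of each $o\in N(s')$ with $m^j_{os'}>0$, excluding the vertex of which its parent is a copy. Each such copy of $o$ has as children one copy, at level $j-1$, of each vertex of $N(o)-s'$. Copies at level $0$ have no children, so there are at most $k^{2h}$ copies of vertices of $X$. Let $\mu_u$ be the number of copies of $u$. Unwinding \eqref{eq:recursion} gives
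\[
r^h_s=\sum_{s'\in Y}\mu_{s'}q_{s'}-\sum_{o\in X}\mu_oq_o .
\]
If $os'$ is an edge, then each copy of $o$ is adjacent in the tree to a copy of $s'$, and no copy of $s'$ is adjacent to two copies of $o$. Thus $\mu_o\le\mu_{s'}$. It follows that, for $i\ge1$, the set $C_i=\{o\in X:\mu_o\ge i\}$ has all its neighbors in $\{s'\in Y:\mu_{s'}\ge i\}$. Hence $r^h_s\ge\sum_{i\ge1}\bigl(q(N(C_i))-q(C_i)\bigr)\ge0$.

Next, fix $h<H$ and $o\in X$, and let $s^*$ be a neighbor of $o$ with the largest value of $r^h$. By \eqref{eq:recursion}, monotonicity in $h$, and Lemma \ref{lem:numeric},
\[
q_o\le m^{h+1}_{os^*}+\sum_{s\in N(o)-s^*}\bigl(r^h_s+m^h_{os}\bigr)
\le\Bigl(\sum_{s\in N(o)}(\theta r^h_s)^{1/p}\Bigr)^p+\Bigl(\sum_{s\in N(o)}(m^{h+1}_{os})^{1/p}\Bigr)^p .
\]
The triangle inequality for the $p$-norm on $\reals^2$ then gives
\[
q_o^{1/p}\le\sum_{s\in N(o)}\bigl(\theta r^h_s+m^{h+1}_{os}\bigr)^{1/p}.
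\]
We charge each term on the right to its vertex $s$. Using concavity, $|N(s)|\le k$, and $k\theta\ge1$, the total charge to $s$ is at most
\[
k^{1-1/p}\bigl(k\theta r^h_s+q_s-r^{h+1}_s\bigr)^{1/p}\le k\theta^{1/p}\bigl(q_s+r^h_s-r^{h+1}_s\bigr)^{1/p}.
\]
Here $k\theta^{1/p}=\rho$. Finally, we average over $h=0,\dots,H-1$. The differences $r^h_s-r^{h+1}_s$ sum to at most $q_s$, so by concavity the average charge to $s$ is at most $\rho(1+1/H)^{1/p}q_s^{1/p}$.
\end{proof}

\begin{theorem}
\label{thm:exchange}
For fixed $k\ge2$ and $\epsilon\in(0,1]$, Algorithm \ref{alg:ls} runs in polynomial time. In any $k$-exchange system it is a $\rho_k+1+\epsilon$ approximation for monotone submodular objectives and a $\rho_k+\epsilon$ approximation for linear objectives.
\end{theorem}
\begin{proof}
Let $S$ be the output, and take an exchange graph for $O$ and $S$. For $o\in O\setminus S$ put $q_o=\score(v_S(o))$. If $C\subseteq O\setminus S$ and $|C|\le t$, then $(C,N(C))$ is a replacement, and $q^{C,N(C)}_o\ge q_o$ for each $o\in C$ by Lemma \ref{lem:marginals}. Since the algorithm has stopped, $q(C)\le q(N(C))$. Lemma \ref{lem:marginals}, inequality \eqref{eq:score}, and Lemma \ref{lem:local} now give
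\begin{equation}
\label{eq:local}
f(O\mid S)\le n\alpha+\alpha\sum_{o\in O\setminus S}q_o^{1/p}\le\delta M+\rho(1+\delta)\,\alpha\sum_{s\in S\setminus O}q_s^{1/p}.
\end{equation}
By Lemma \ref{lem:scores}, the right side is at most $\delta f(O)+\rho(1+\delta)f(S\setminus O)$. In general $f(O)\le f(S)+f(O\mid S)$, and so $(1-\delta)f(O)\le(1+\rho(1+\delta))f(S)$. If $f$ is linear, then $f(O)=f(O\cap S)+f(O\mid S)$, and so $(1-\delta)f(O)\le\rho(1+\delta)f(S)$. Since $\delta(1+2\rho)/(1-\delta)\le4k\delta=\epsilon$, both ratios follow.

Each replacement increases the integer $q(S)$, which never exceeds $n(M/\alpha)^p\le n^3/\delta^2$. Each iteration examines $n^{O(kt)}$ pairs $(A,B)$.
\end{proof}

\section{A Lower Bound for $k$-Exchange Systems}

We hide a large independent set in a system that looks like a uniform matroid. This is the approach of Nemhauser and Wolsey \cite{NW} and of Feldman, Harshaw, and Karbasi \cite{FHK}. The difficulty here is that the system must have an exchange graph for \emph{every} pair of independent sets. A single graph of high girth, as in the tight examples for local search \cite{HS}, handles only one pair. We therefore let the density of the hidden set grow very slowly, and construct suitable graphs at every scale.

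Fix $k\ge3$ and $0<\eta<1/4$. Graphs in this section may have loops and parallel edges. The degree of a vertex is the number of edges containing it, and $\|X\|$ denotes the number of edges with all their ends in $X$.

We use three facts about a uniformly random simple cubic graph on $N$ vertices, as $N\to\infty$ through even values. With probability tending to $1$ it is Hamiltonian \cite{RW}. With probability tending to $1$, every set of $y\le N/2$ vertices is left by at least $y/10$ edges \cite{Bol88}. For any fixed $g$, its girth exceeds $g$ with probability tending to a positive constant \cite{Bol80}. Hence, for each $g$, a graph with all three properties exists for every large even $N$.

\begin{lemma}
\label{lem:graphs}
Let $c=\eta/42$. There are graphs with $b$ vertices, $h$ edges, and maximum degree at most $k$, as follows.
\begin{enumerate}
\item[(a)] For $b\ge1$ and $b\le h\le(k-1)b$, there is one in which $\|X\|\le h|X|/b-1/b$ whenever $0<|X|<b$.
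\item[(b)] For each $g\ge1$ there is an integer $b(g)$ with the following property. For $b\ge b(g)$ and $(1+\eta/2)b\le h\le kb/2$, there is one that has no cycle of length at most $g$, and in which $\|X\|\le h|X|/b-c\min\{|X|,b-|X|\}$ for all $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both constructions start from a cycle on the vertices $1,\dots,b$ (a loop if $b=1$, and a double edge if $b=2$). To \emph{spread} the points $1,\dots,N$ over the cycle, let $d=N/b$ and place the points $\lfloor(j-1)d\rfloor+1,\dots,\lfloor jd\rfloor$ at vertex $j$. An arc of $x$ consecutive vertices then holds $\lfloor xd\rfloor$ or $\lceil xd\rceil$ points. In both constructions we will have $d\le k-2$, so each vertex holds at most $k-2$ points.

For (a), spread $N=h-b$ points and turn each into a loop. An arc of $x<b$ vertices spans $x-1$ edges of the cycle and at most $xd+1-1/b$ loops, for a total of at most $hx/b-1/b$. Summing over the maximal arcs of $X$ proves the claim.

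For (b), let $N=2(h-b)$, so that $\eta\le d\le k-2$. If $b>g$ is large enough, there is a Hamiltonian cubic graph $F$ on $N$ points with the expansion property above and with girth greater than $kg$. Number its points along a Hamilton cycle and spread them. The remaining edges of $F$ form a perfect matching, and we call them \emph{chords}. For each chord, add an edge between the vertices holding its ends. The resulting graph has $h$ edges and maximum degree at most $k$.

A cycle of length at most $g<b$ in this graph would consist of at least one chord, together with disjoint arcs (possibly single vertices) that join consecutive chords. Replacing each arc by the corresponding path of the Hamilton cycle would give a cycle in $F$ with at most $(k-2)g$ points. So there is no such cycle.

Now let $X$ have size $x$ with $0<x<b$. Suppose that it consists of $r$ maximal arcs, holds $y$ points, and is left by $z$ chords. Then $|y-dx|\le r$, and so
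\[
\|X\|=x-r+\frac{y-z}2\le\frac{hx}b-\frac{r+z}2 .
\]
At most $2r+z$ edges of $F$ leave the points held by $X$. Hence
\[
10(2r+z)\ge\min\{y,N-y\}\ge\eta\min\{x,b-x\}-r,
\]
which gives $(r+z)/2\ge c\min\{x,b-x\}$.
\end{proof}

We may assume that $b(g)$ is nondecreasing and at least $2/\eta$. Let $\gamma=\min\{b(1)^{-2},c/2\}$. Choose slopes $1+\eta=\sigma_0<\sigma_1<\dots<\sigma_J=k/2-\eta$ with $\sigma_j-\sigma_{j-1}\le\gamma$. Define breakpoints by
\[
\tau_0=0,\qquad g_j=1+\lceil k\tau_{j-1}/\gamma\rceil,\qquad\tau_j=\tau_{j-1}+b(g_j)\qquad(1\le j\le J).
\]
Let $L$ be the convex piecewise linear function with $L(0)=0$ whose slope is $\sigma_j$ on $[\tau_j,\tau_{j+1}]$, where $\tau_{J+1}=\infty$. For integers $x\ge0$ put $\ell(x)=\lfloor L(x)\rfloor$. Then $\ell$ is strictly increasing, $\ell(x)=x$ for $x<1/\eta$, and $\ell(x)/x\to k/2-\eta$ as $x\to\infty$.

\begin{lemma}
\label{lem:profile}
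For all integers $i\ge0$ and $b\ge1$, there is a graph with $b$ vertices, $\ell(i+b)-\ell(i)$ edges, and maximum degree at most $k$, in which $\|X\|\le\ell(i+|X|)-\ell(i)$ for every $X$.
\end{lemma}
\begin{proof}
Let $D(x)=L(i+x)-L(i)$ and $\phi=L(i)-\ell(i)$, so that $\ell(i+x)-\ell(i)=\lfloor\phi+D(x)\rfloor$. The required number of edges is $h=\lfloor\phi+D(b)\rfloor$. It satisfies $b\le h\le\lceil kb/2\rceil\le(k-1)b$. If $b\ge2/\eta$, it also satisfies $(1+\eta/2)b\le h\le kb/2$.

We must ensure that $\|X\|\le\phi+D(x)$ whenever $0<x=|X|<b$. Let $\Delta(x)=xD(b)/b-D(x)$. Since $hx/b\le\phi+xD(b)/b$, it is enough to have
\begin{equation}
\label{eq:sparse}
\|X\|\le hx/b-\Delta(x).
\end{equation}
Only breakpoints in the open interval $(i,i+b)$ contribute to $\Delta$. A breakpoint $\tau_j=i+u$ contributes
\begin{equation}
\label{eq:break}
(\sigma_j-\sigma_{j-1})\Bigl(\frac xb(b-u)-\max\{0,x-u\}\Bigr)\le(\sigma_j-\sigma_{j-1})\min\{x,u\}\,\frac{b-x}b .
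\end{equation}

Suppose first that the interval contains at most one breakpoint. Then $\Delta(x)\le\gamma\min\{x,b-x\}$. If $b<b(1)$, this is at most $1/b$, and the graph of Lemma \ref{lem:graphs}(a) satisfies \eqref{eq:sparse}. If $b\ge b(1)$, the graph of Lemma \ref{lem:graphs}(b) with $g=1$ does.

Otherwise, let $\tau_j$ be the last breakpoint in the interval. Then $b\ge\tau_j-\tau_{j-1}=b(g_j)$, and we use Lemma \ref{lem:graphs}(b) with $g=g_j$. If $x\le g_j$, then $X$ spans a forest and $\|X\|\le x\le D(x)$. If $x>g_j$, then by \eqref{eq:break} the breakpoints before $\tau_j$ together contribute at most $k\tau_{j-1}(b-x)/b\le\gamma x(b-x)/b$. Thus $\Delta(x)\le2\gamma\min\{x,b-x\}\le c\min\{x,b-x\}$, and \eqref{eq:sparse} holds.
\end{proof}

For an integer $m\ge1$ and a set $O\subseteq\ground$, define
\[
\I_O=\bigl\{T\subseteq\ground:\ |T\setminus O|\le m\ \text{ and }\ |T\cap O|\le\ell(m-|T\setminus O|)\bigr\}.
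\]

\begin{lemma}
\label{lem:system}
The family $\I_O$ is a $k$-exchange system.
\end{lemma}
\begin{proof}
It is downward-closed because $\ell$ is increasing. Let $A,B\in\I_O$. We construct a bipartite graph between $A\setminus B$ and $B\setminus A$, of maximum degree at most $k$, such that every $T\subseteq A\cup B$ spanning no edge lies in $\I_O$. This implies the condition of Definition \ref{def:exchange}. It is also symmetric in $A$ and $B$, so we may assume $|A\setminus O|\le|B\setminus O|$.

First match as many elements of $A\setminus B$ as possible to elements of $B\setminus A$, matching elements of $O$ with elements of $O$, and elements outside $O$ with elements outside $O$. If $|A\cap O|\le|B\cap O|$, then all of $A\setminus B$ is matched. In this case any $T$ as above has $|T\cap O|\le|B\cap O|$ and $|T\setminus O|\le|B\setminus O|$, and we are done.

Otherwise, the unmatched elements form a set $P\subseteq A\cap O$ of size $|A\cap O|-|B\cap O|$ and a set $Q\subseteq B\setminus O$ of size $b=|B\setminus O|-|A\setminus O|$. Put $i=m-|B\setminus O|$. Then $|B\cap O|\le\ell(i)$ and $|A\cap O|\le\ell(i+b)$. Leave $\ell(i)-|B\cap O|$ elements of $P$ isolated, or all of $P$ if it has fewer elements. At most $\ell(i+b)-\ell(i)$ elements of $P$ remain. If there are any, identify them with distinct edges of the graph of Lemma \ref{lem:profile} on the vertex set $Q$, and join each to the ends of its edge. All degrees are at most $k$.

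Let $T\subseteq A\cup B$ span no edge, and let $x=|Q\setminus T|$. Then $|T\setminus O|\le|B\setminus O|-x=m-i-x$. Each non-isolated element of $P\cap T$ corresponds to an edge inside $Q\setminus T$. Therefore
\[
|T\cap O|\le|B\cap O|+\bigl(\ell(i)-|B\cap O|\bigr)+\bigl(\ell(i+x)-\ell(i)\bigr)=\ell(i+x)\le\ell(m-|T\setminus O|).\qedhere
\]
\end{proof}

\begin{theorem}
\label{thm:lower}
Fix $k\ge3$ and $\epsilon>0$. No randomized algorithm making polynomially many oracle queries attains, in expectation and in every $k$-exchange system, the ratio $k/2-\epsilon$ for the objective $f(T)=|T|$. No such algorithm attains the ratio $(1-e^{-2/k})^{-1}-\epsilon$ for all monotone submodular objectives.
\end{theorem}
\begin{proof}
Suppose that the algorithm makes $O(n^\kappa)$ queries, where $\kappa$ is a positive integer. Choose a small constant $\eta<1/\kappa$ and then a large constant $m$. Put $r=\ell(m)$, and let $O$ be a uniformly random $r$-element subset of $\ground$. Then $O\in\I_O$.

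Let $\mathcal U$ be the uniform matroid of rank $m$. Since $\ell$ is strictly increasing, $\mathcal U\subseteq\I_O$, and every set in $\I_O$ has size at most $r$. Since $\ell(x)=x$ for $x\le\kappa$, every $T\in\I_O$ with $|T\cap O|\le\kappa$ lies in $\mathcal U$. Hence $\I_O$ and $\mathcal U$ agree on $T$ unless $|T|\le r$ and $|T\cap O|>\kappa$.

For the submodular bound, let $\lambda=1-1/r$. Define $\psi(a)=\lambda^a$ for $0\le a\le\kappa$, and $\psi(a)=\lambda^\kappa(1-(a-\kappa)/r)$ for $\kappa\le a\le r$. This function is nonnegative, decreasing, and convex, and $\psi(a)\le\lambda^a$. Put
\[
f_O(T)=\min\bigl\{1-\kappa/r,\ 1-\psi(|T\cap O|)\lambda^{|T\setminus O|}\bigr\},\qquad
f_0(T)=\min\bigl\{1-\kappa/r,\ 1-\lambda^{|T|}\bigr\}.
\]
The marginal values of $1-\psi(a)\lambda^b$ in $a$ and in $b$ are nonnegative and nonincreasing in both variables. Truncation at a constant preserves monotone submodularity, so $f_O$ is monotone submodular, as is $f_0$. We have $f_O(O)=1-\kappa/r$. Choose a constant $R\ge r$ with $\lambda^R\le\kappa/r$. Then $f_O(T)=f_0(T)$ unless $|T|\le R$ and $|T\cap O|>\kappa$.

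A fixed set of size at most $R$ contains more than $\kappa$ elements of $O$ with probability $O(n^{-\kappa-1})$. Run the algorithm on $\mathcal U$, with the objective $|T|$ or $f_0$, and count its output as one more query. This run is independent of $O$. With probability $1-O(1/n)$, none of its queries is a set of size at most $R$ with more than $\kappa$ elements of $O$. In that event, the run on $\I_O$ with the objective $|T|$ or $f_O$ is identical. Its output then has size at most $m$, and $f_O$-value at most $1-\lambda^m$.

Letting $n\to\infty$, the two ratios are at least $r/m$ and $(1-\kappa/r)/(1-\lambda^m)$, respectively. As $m\to\infty$ and then $\eta\to0$, these tend to $k/2$ and $(1-e^{-2/k})^{-1}$.
\end{proof}

Since $(1-e^{-y})^{-1}>1/y+1/2$ for $y>0$, Theorems \ref{thm:exchange} and \ref{thm:lower} give the following.

\begin{corollary}
For every $k\ge4$, the infimum of the ratios attainable in polynomial time in $k$-exchange systems is $k/2$ for linear objectives. For monotone submodular objectives, it is greater than $(k+1)/2$ and at most $(k+2)/2$.
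\end{corollary}

\section{The Algorithm for $k$-Set Packing}

Theorem \ref{thm:lower} shows that we must use more than the exchange property to get below $k/2$. We now suppose that $\I$ consists of the independent sets of a given $(k+1)$-claw free graph on $\ground$. Throughout this section and the next, we assume that
\begin{equation}
\label{eq:params}
1/\epsilon\text{ is an integer},\qquad\epsilon\le1/80,\qquad T=\epsilon^{-1/\epsilon},\qquad k\ge16T/\epsilon^2 .
\end{equation}
We also assume $k\le4n$, since otherwise the best singleton is a $k/4$ approximation.

We begin by attaching a claimed marginal value to each element. Let $\Lambda=6n/\epsilon$, and scale $f$ so that $M=\Lambda^2$. An \emph{item} is a pair in $V=\ground\times\{1,\dots,\Lambda\}$. The item $u=(e,i)$ has \emph{label} $a_u=i$ and \emph{weight} $w_u=i^2$. Two items \emph{conflict} if their elements are equal or adjacent. We write $N[u]$ for the set of items conflicting with $u$, which includes $u$ itself. We evaluate $f$ on a set of items by evaluating it on their elements.

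The algorithm maintains a vector $x\in[0,1]^V$, and we write $X(U)=\sum_{u\in U}w_ux_u$. To round $x$, it keeps a partial solution $S$ and a vector $z\ge0$. An item $u$ is \emph{live} if $z_u>0$. Only items with $x_u>0$ will ever be live. For live $u$ and $U\subseteq V$, define
\[
g_u=z(N[u])+\epsilon k\,\frac{z_u}{x_u},\qquad d_U(u)=a_u-z(N[u]\setminus U),\qquad
\Phi(z)=\sum_{u\text{ live}}z_u(2a_u-g_u).
\]
Up to a change of variables, $\Phi$ is the potential of \cite{HM}, with each conflict charged by the geometric mean of the two weights in place of their arithmetic mean. We call $z$ \emph{stable} if $|g_u-a_u|\le\epsilon$ for every live $u$. A set $I$ of live items is \emph{good} if no two of them conflict and $f(I\mid S)\ge(1-\epsilon)w(I)$.

Each phase of the rounding ends in one of two ways. To \emph{accept} a good set $I$, we add its elements to $S$ and set $z_u=0$ for every $u$ that conflicts with an item of $I$. To \emph{discard} a set $D$ of live items, we add it to a set $Z$ and set $z_u=0$ for every $u\in D$. The rounding procedure is Algorithm \ref{alg:round}. An item that is not live never becomes live, so $S$ is always independent.

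\begin{algorithm}[ht]
\caption{Rounding a Vector $x$}
\label{alg:round}
\DontPrintSemicolon
$S\gets\emptyset$, $Z\gets\emptyset$, and $z_u\gets a_ux_u/k$ for all $u\in V$\;
\While{some item is live}{
  \While{some live $u$ has $|g_u-a_u|>\epsilon$}{
    Change $z_u$ by $\epsilon x_u/k$, upward if $g_u<a_u$ and downward otherwise\;
  }
  \lIf{no item is live}{\Break}
  Let $v$ be a live item of largest label, $a\gets a_v$, and $I_0\gets\{v\}$\;
  \eIf{$I_0$ is not good}{
    Discard $I_0$\;
  }{
    \For{$j=0,1,2,\dots$}{
      Let $U_j$ be the set of live items that conflict with an item of $I_j$\;
      $\lambda_j\gets(1/4+j\epsilon)a$ and $D_j\gets\{u\in U_j:d_{U_j}(u)>\lambda_j\}$\;
      \lIf{$z(D_j)\le\epsilon a$}{accept $I_j$ and \Break}
      \lIf{$D_j$ has no good subset of size $\epsilon^{-(j+1)}$}{discard $D_j$ and \Break}
      Let $I_{j+1}$ be a good subset of $D_j$ of size $\epsilon^{-(j+1)}$\;
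    }
  }
}
\Return $(S,Z)$\;
\end{algorithm}

The outer procedure, Algorithm \ref{alg:cut}, guesses the total weight $W$ of the items representing $O$. It then repeatedly moves $x$ away from the discarded items, with step size $\beta=1/(|V|\Lambda^4)$.

\begin{algorithm}[ht]
\caption{Round or Cut}
\label{alg:cut}
\DontPrintSemicolon
\KwIn{A $(k+1)$-claw free graph, an oracle for $f$, and the parameters $k$ and $\epsilon$}
\For{$W=1,\dots,n\Lambda^2$}{
  $x\gets0$\;
  \For{$n/\beta+1$ rounds}{
    \uIf{$X(V)\le W-1$}{$c\gets-w$\;}
    \uElseIf{$x(N[u])\ge k+1$ for some $u\in V$}{$c\gets\one_{N[u]}$\;}
    \Else{
      Run Algorithm \ref{alg:round} on $x$ to obtain $(S,Z)$, and record $S$\;
      $c_u\gets w_u$ for $u\in Z$, and $c_u\gets0$ for $u\notin Z$\;
    }
    $x\gets x-\beta c$, with every coordinate clipped to $[0,1]$\;
  }
}
\Return the best recorded set (or $\emptyset$ if there is none)\;
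\end{algorithm}

\section{Analysis of Algorithms \ref{alg:round} and \ref{alg:cut}}

Whenever Algorithm \ref{alg:round} is called, $x(N[u])\le k+1$ for all $u$, and each $x_u$ is a multiple of $\beta$. These are the only properties of $x\in[0,1]^V$ that the next three lemmas use. The coordinate $z_u$ is always a multiple of $\epsilon x_u/k$, so it never becomes negative. Also $d_U(u)\le a_u\le a$, so $D_j$ is empty once $\lambda_j\ge a$. Thus each phase ends with $j\le1/\epsilon$, and only searches for good sets of size at most $T$.

We first record two consequences of stability. If $z$ is stable and $u$ is live, then $\epsilon kz_u/x_u\le a_u+\epsilon\le2a_u$, and so
\begin{equation}
\label{eq:cap}
a_uz_u\le\frac{2w_ux_u}{\epsilon k}.
\end{equation}
Next, let the \emph{cost} of a set $U$ of live items be the decrease in $\Phi$ when $z$ is set to $0$ on $U$. Expanding the quadratic form shows that, for stable $z$,
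\begin{equation}
\label{eq:cost}
\operatorname{cost}(U)=\sum_{u\in U}z_u\bigl(2a_u-g_u-z(N[u]\setminus U)\bigr)\le\sum_{u\in U}z_u\bigl(d_U(u)+\epsilon\bigr).
\end{equation}

The constant $1/4$ arises in the following lemma.

\begin{lemma}
\label{lem:accept}
If $I_j$ is accepted, then $\operatorname{cost}(U_j)\le(1/4+10\epsilon)f(I_j\mid S)$, where $S$ is the solution before the acceptance.
\end{lemma}
\begin{proof}
We have $d_{U_j}(u)\le\lambda_j$ on $U_j\setminus D_j$ and $d_{U_j}(u)\le a$ on $D_j$. Since $a\ge1$ and $z(D_j)\le\epsilon a$, inequality \eqref{eq:cost} gives
\[
\operatorname{cost}(U_j)\le(\lambda_j+\epsilon a)\,z(U_j)+\epsilon a^2 .
\]
By stability, $z(N[u])\le(1+\epsilon)a$ for each live $u$. If $j=0$, the cost is therefore at most $(1/4+\epsilon)(1+\epsilon)a^2+\epsilon a^2\le(1/4+3\epsilon)w(I_0)$.

Suppose that $j\ge1$. Then $z(U_{j-1})\le2a|I_{j-1}|=2\epsilon a|I_j|$. Each $u\in I_j$ lies in $D_{j-1}$, so $z(N[u]\setminus U_{j-1})<a_u-\lambda_{j-1}$, and in particular $a_u>a/4$. Hence
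\[
z(U_j)\le z(U_{j-1})+\sum_{u\in I_j}z(N[u]\setminus U_{j-1})\le\sum_{u\in I_j}(a_u-\lambda_{j-1}+2\epsilon a).
\]
Now $\lambda_j+\epsilon a=\lambda_{j-1}+2\epsilon a$, and the inequality of arithmetic and geometric means gives
\[
(\lambda_{j-1}+2\epsilon a)(a_u-\lambda_{j-1}+2\epsilon a)\le\tfrac14(a_u+4\epsilon a)^2\le\tfrac14(1+16\epsilon)^2w_u .
\]
Moreover $\epsilon a^2\le\epsilon^2a^2|I_j|\le16\epsilon^2w(I_j)$. The cost is thus at most $(1/4+8\epsilon+80\epsilon^2)w(I_j)\le(1/4+9\epsilon)w(I_j)$.

In both cases the lemma follows from $f(I_j\mid S)\ge(1-\epsilon)w(I_j)$.
\end{proof}

\begin{lemma}
\label{lem:round}
Algorithm \ref{alg:round} runs in time $n^{O(T)}$, and its output satisfies
\[
(1-2\epsilon)\frac{X(V)}k\le\Bigl(\frac14+10\epsilon\Bigr)f(S)+\frac{4X(Z)}{\epsilon k}.
\]
\end{lemma}
\begin{proof}
At the start, $a_ua_{u'}\le(w_u+w_{u'})/2$ and the symmetry of conflicts give
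\[
\sum_uz_u\,z(N[u])\le\frac1{k^2}\sum_uw_ux_u\,x(N[u])\le\frac{k+1}{k^2}X(V).
\]
So the initial potential is at least $\bigl(2-\frac{k+1}k-\epsilon\bigr)X(V)/k\ge(1-2\epsilon)X(V)/k$.

Changing $z_u$ by $h$ changes $\Phi$ by $2h(a_u-g_u)-h^2(1+\epsilon k/x_u)$. In a stabilizing step $|h|=\epsilon x_u/k$, and this change is at least $|h|(2\epsilon-\epsilon/k-\epsilon^2)\ge\epsilon^2\beta/k$. Thus stabilization only increases $\Phi$. Accepting a set decreases $\Phi$ by at most the amount in Lemma \ref{lem:accept}, and these amounts sum to at most $(1/4+10\epsilon)f(S)$. By \eqref{eq:cost} and \eqref{eq:cap}, discarding a set $D$ costs at most $2\sum_{u\in D}a_uz_u\le4X(D)/(\epsilon k)$. The discarded sets are disjoint and the final potential is $0$, so the inequality follows.

For the running time, note that each phase removes a live item, so there are at most $|V|$ phases. We always have $\Phi\le\sum_{u\text{ live}}(2a_uz_u-\epsilon kz_u^2/x_u)\le|V|\Lambda^2$. We also have $\Phi\ge0$ at the start of each phase: this holds initially, and zeroing coordinates of a stable vector leaves $g_u\le2a_u$ for all live $u$. So each phase makes polynomially many stabilizing steps. Good subsets are found by enumeration.
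\end{proof}

We now represent the optimum by items. Give each $o\in O$ the label $\lfloor\sqrt{v_\emptyset(o)}\rfloor$, omit the elements of label $0$, and call the resulting set of items $O^*$. Rounding loses at most $2\Lambda$ per element, and $2n\Lambda=\epsilon M/3$. By Lemma \ref{lem:marginals},
\begin{equation}
\label{eq:Ostar}
(1-\epsilon/3)f(O)-f(\emptyset)\le w(O^*)\le f(O).
\end{equation}
Since the graph is $(k+1)$-claw free, $|O^*\cap N[u]|\le k$ for every item $u$.

The next lemma is the step that handles submodularity. Each discarded set $D_j$ carries substantial fractional weight, yet contains only a few items of $O^*$ that have kept their value. The items of $O^*$ that have lost their value can be charged to the solution $S$.

\begin{lemma}
\label{lem:cut}
The output of Algorithm \ref{alg:round} satisfies
\[
w(O^*\cap Z)\le\frac{X(Z)}2+\frac{f(O)-f(O\mid S)}\epsilon .
\]
\end{lemma}
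\begin{proof}
Let $S$ be the final solution, and let $O'$ consist of the items $u=(o,i)\in O^*$ with $v_S(o)\ge(1-\epsilon)w_u$. Each difference $v_\emptyset(o)-v_S(o)$ is nonnegative, by submodularity if $o\notin S$, and because $v_\emptyset(o)\ge0$ if $o\in S$. For an item $u\in O^*\setminus O'$, the difference is at least $\epsilon w_u$. Summing with Lemma \ref{lem:marginals} gives
\[
\epsilon\,w(O^*\setminus O')\le f(O)-f(O\mid S).
\]

It remains to show that $w(O'\cap D)\le X(D)/2$ for each discarded set $D$. No element of an item of $O'$ lies in $S$. So, by Lemma \ref{lem:marginals}, at every moment of the run every set of live items of $O'$ is good. In particular, a discarded singleton $I_0$ is disjoint from $O'$. A discarded set $D_j$ contains fewer than $T$ items of $O'$, and so $w(O'\cap D_j)\le Ta^2$. On the other hand, $z(D_j)>\epsilon a$ and every label in $D_j$ exceeds $a/4$. By \eqref{eq:cap} and \eqref{eq:params},
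\[
X(D_j)\ge\frac{\epsilon k}2\sum_{u\in D_j}a_uz_u\ge\frac{\epsilon^2k}8a^2\ge2Ta^2.\qedhere
\]
\end{proof}

\begin{theorem}
\label{thm:packing}
Under the assumptions \eqref{eq:params}, Algorithm \ref{alg:cut} runs in time $n^{O(T)}$ and is a $(1/4+12\epsilon)k$ approximation for maximizing a monotone submodular function over the independent sets of a $(k+1)$-claw free graph.
\end{theorem}
\begin{proof}
The running time follows from Lemma \ref{lem:round}. Consider the iteration with $W=w(O^*)$. By \eqref{eq:Ostar}, $W\ge(1-\epsilon)f(O)\ge\Lambda^2/2\ge18/\epsilon^2$. Let $\ALG$ be the value of the output, and suppose for a contradiction that
\begin{equation}
\label{eq:fail}
(1/4+10\epsilon)\ALG\le(1-4\epsilon)W/k .
\end{equation}
In particular, $\ALG\le4W/k$. Let $x^*$ be the indicator vector of $O^*$. We claim that $c\cdot(x-x^*)\ge1$ in every round.

This is immediate in the first two branches, since $w\cdot x^*=W$ and $x^*(N[u])\le k$. In the third branch, $X(V)>W-1\ge(1-\epsilon)W$. Lemma \ref{lem:round} and \eqref{eq:fail} give
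\[
\frac{4X(Z)}{\epsilon k}\ge(1-3\epsilon)\frac Wk-(1-4\epsilon)\frac Wk,\qquad\text{that is,}\qquad X(Z)\ge\frac{\epsilon^2W}4 .
\]
By monotonicity, $f(O)-f(O\mid S)\le f(S)\le4W/k$. Since $k\ge64/\epsilon^3$, Lemma \ref{lem:cut} yields
\[
c\cdot(x-x^*)=X(Z)-w(O^*\cap Z)\ge\frac{\epsilon^2W}8-\frac{4W}{\epsilon k}\ge\frac{\epsilon^2W}{16}\ge1,
\]
as claimed.

In every branch $\|c\|_2^2\le1/\beta$, and therefore
\[
\|x-\beta c-x^*\|_2^2\le\|x-x^*\|_2^2-2\beta+\beta .
\]
Clipping does not increase the distance to $x^*$. So the squared distance starts at $|O^*|\le n$ and falls by at least $\beta$ in each of $n/\beta+1$ rounds, which is impossible. Hence \eqref{eq:fail} is false, and
\[
\frac{f(O)}{\ALG}\le\frac{(1/4+10\epsilon)k}{1-5\epsilon}\le(1/4+12\epsilon)k.\qedhere
\]
\end{proof}

The exponent in the running time does not depend on $k$. If instead we regard $k$ as a large constant, we may take $1/\epsilon=\lfloor\ln k/(2\ln\ln k)\rfloor$. Then $T\le\sqrt k$, and \eqref{eq:params} holds.

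\begin{corollary}
\label{cor:packing}
Monotone submodular $k$-set packing has a deterministic polynomial-time approximation with ratio $k/4+O(k\log\log k/\log k)$. By \cite{HM,Hu}, the constant $1/4$ is optimal unless $\mathsf{NP}\subseteq\mathsf{BPP}$.
\end{corollary}

\section{Non-Monotone Objectives}
\label{sec:nonmon}

We now let $f$ be any nonnegative submodular function. Following Gupta et al.\ \cite{Gupta} and Feldman, Harshaw, and Karbasi \cite{FHK}, we compute several disjoint solutions $S_1,\dots,S_\nu$ and search inside each of them. Submodularity and nonnegativity give $\sum_if(S_i\mid O)\ge f(\bigcup_iS_i\mid O)\ge-f(O)$, that is,
\begin{equation}
\label{eq:disjoint}
\sum_{i=1}^\nu\bigl(f(O)-f(O\cup S_i)\bigr)\le f(O).
\end{equation}
On each $S_i$ we run the deterministic $3$-approximation of Buchbinder, Feldman, Naor, and Schwartz \cite{BFNS} for unconstrained maximization of a nonnegative submodular function. Let $\ALG$ be the best value among $\emptyset$, the sets $S_i$, and these subsets. Then $f(O\cap S_i)\le3\ALG$ for each $i$.

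\begin{theorem}
\label{thm:nonmon}
For nonnegative submodular objectives and fixed $k\ge2$, there is a deterministic polynomial-time $k/2+O(\sqrt k)$ approximation in $k$-exchange systems. The guarantees of Theorem \ref{thm:packing} and Corollary \ref{cor:packing} can also be attained for such objectives.
\end{theorem}
\begin{proof}
For $k$-exchange systems, take $\epsilon=1$ and $\nu=\lceil\sqrt k\,\rceil$. Allow only those replacements in Algorithm \ref{alg:ls} in which all the marginal values being scored are nonnegative. Let $S_i$ be its output on the ground set $\ground\setminus\bigcup_{j<i}S_j$, and let $O_i=O\setminus\bigcup_{j<i}S_j$. Lemma \ref{lem:scores} still holds. The proof of \eqref{eq:local} does not use the optimality of $O$, and it applies to $O_i$ and $S_i$ once we delete from the exchange graph those $o\in O_i$ with $v_{S_i}(o)<0$. This gives $f(O_i\cup S_i)\le(k/2+2)f(S_i)+f(O)/(4k)$. Since $f$ is subadditive, $f(O\cup S_i)\le f(O_i\cup S_i)+3\nu\ALG$. Averaging over $i$ and using \eqref{eq:disjoint}, we obtain
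\[
\Bigl(1-\frac1\nu-\frac1{4k}\Bigr)f(O)\le\Bigl(\frac k2+2+3\nu\Bigr)\ALG,
\]
which proves the first claim.

For claw free graphs, the optimality of $O$ gives $v_\emptyset(o)\ge f(o\mid O-o)\ge0$. Hence $O^*$ is well defined, and Lemmas \ref{lem:accept}--\ref{lem:cut} hold with the same proofs. If $f(\emptyset)\ge\epsilon f(O)/2$, the empty set is good enough. Otherwise \eqref{eq:Ostar} again gives $W=w(O^*)\ge(1-\epsilon)f(O)$.

Let $\nu=64/\epsilon^3$ and $\beta=1/(\nu^2|V|\Lambda^4)$. We replace the third branch of Algorithm \ref{alg:cut} by $\nu$ calls to Algorithm \ref{alg:round}. Let $Y_i$ be the set of items whose elements lie in $\bigcup_{j<i}S_j$. The $i$th call receives $x$ with the coordinates in $Y_i$ set to $0$, and returns $(S_i,Z_i)$. The sets $S_i$ are disjoint, and $Z_i\cap Y_i=\emptyset$. We set $c_u=w_u\cdot|\{i:u\in Y_i\cup Z_i\}|$, so that again $\|c\|_2^2\le1/\beta$.

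Assume \eqref{eq:fail}. Zeroing $Y_i$ lowers the left side of Lemma \ref{lem:round} by at most $X(Y_i)/k\le4X(Y_i)/(\epsilon k)$. So, as before, $X(Y_i\cup Z_i)\ge\epsilon^2W/4$. Lemma \ref{lem:marginals} gives $w(O^*\cap Y_i)\le\sum_{j<i}f(O\cap S_j)\le3\nu\ALG$. Summing Lemma \ref{lem:cut} over $i$ and applying \eqref{eq:disjoint}, we find
\[
c\cdot(x-x^*)\ge\frac{\nu\epsilon^2W}8-\frac{f(O)+\nu\ALG}\epsilon-3\nu^2\ALG
\ge\frac{8W}\epsilon-\frac{2W}\epsilon-\frac{16\nu^2W}k\ge1,
\]
where we used $\ALG\le4W/k$ and $k\ge16\nu^2$. The rest of the proof of Theorem \ref{thm:packing} is unchanged.
\end{proof}

\section{Open Questions}

Our results fall short of the exact threshold for monotone submodular objectives in $k$-exchange systems. For $k\ge4$ it lies between $(1-e^{-2/k})^{-1}$ and $(k+2)/2$, and we do not know whether either end is the truth. For $k=2$, which includes submodular matching, the corresponding gap is between $e/(e-1)$ and $2$, and we have not improved either bound. For linear objectives, the one remaining case is $k=3$, where the threshold lies between $3/2$ and $1.532$. The second phase of the $3/2+\epsilon$ algorithm in \cite{WYY} relies on a fixed conflict graph, which a general $3$-exchange system does not have.

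The algorithm of \cite{Ward} runs in time polynomial in $1/\epsilon$, while the exponents in our running times grow with $1/\epsilon$. It would be useful to reduce this dependence, and also to find an algorithm for $k$-set packing that beats $(k+2)/2$ for moderate values of $k$. Finally, the ratio $k/4+o(k)$ is now known for linear objectives over the intersection of $k$ matroids \cite{HM}. We leave open whether it can be attained there for submodular objectives, or more generally for matroid $k$-parity.

\end{document}
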